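\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\TV}{d_{\mathsf{TV}}}
\newcommand{\rgg}{\mathsf{RGG}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\He}{\mathsf{He}}
\newcommand{\sco}{\mathsf{s}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

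\title{Algorithmic Decorrelation by Independent Noise:\\ Planted Clique in Random Geometric Graphs\\ and Universality for Dependent Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a general method for removing dependence from the noise of a planted problem, and for introducing it. Our reductions add independent, suitably correlated noise and never inspect their input, so they preserve every signal.

For graphs, we prove that planted clique in the dense random geometric graph on $n$ vertices in dimension $d\ge n^{1+\epsilon}$ is equivalent to planted clique in the \ER\ graph. This holds for every clique size, with an $o(1)$ change in edge density. Under the planted clique conjecture the exponent is optimal, because the geometric problem has an efficient algorithm for $d=o(n/\log n)$.

For additive models, we prove that every random vector in $\R^N$ satisfying a Poincar\'e inequality, and in particular every isotropic log-concave vector, becomes Gaussian up to negligible total variation after adding an independent vector at most $N^\epsilon$ times larger. Conversely, every vector with a smooth log-density is close to the sum of a Gaussian of size $N^{-\epsilon}$ and an independent vector. For noise with both properties, every signal-plus-noise problem has the same computational threshold as its Gaussian version, up to a factor $N^\epsilon$.
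\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A clique of size $k$ planted in the \ER\ graph $G(n,p)$, with $p$ constant, can be found by exhaustive search once $k$ exceeds a multiple of $\log n$. Efficient algorithms are known only for $k=\Omega(\sqrt n)$ \cite{AKS98}, and the planted clique conjecture asserts that none exists for $k=o(\sqrt n)$ \cite{Jer92}. Average-case reductions have carried this conjecture and its variants to sparse PCA, submatrix detection, tensor PCA and many other problems \cite{BR13,MW15,BBH18,BB20}. Most of this theory concerns noise with independent entries. This leaves a basic question. Are the resulting thresholds a property of the signal, or do they rely on independence of the noise?

If the entries stay independent and only their law changes, there are general answers. Brennan, Bresler and Huleihel \cite{BBH19} proved universality of lower bounds for submatrix detection. Lou, Bresler and Pananjady \cite{LBP24,LBP25} constructed reductions between scalar location models and deduced universality for tensor PCA. These reductions change the noise one entry at a time.

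Bresler, Guo and Polyanskiy \cite{BGP23} raised the question for dependent noise and gave the first reduction that removes dependence. They showed that planted dense subgraph is equivalent in $G(n,p)$ and in $G(n,p)$ with randomly added triangles, for planted sets of size up to $n^{1/4}$ divided by logarithmic factors. Bresler and Harbuzova \cite{BH25} then reduced the spiked covariance model to the spiked Wigner model on part of the parameter space. Each of these decorrelating maps is designed for one noise distribution. Each also computes with its input, so the main difficulty is to show that the signal does not disturb the computation.

The standard model of a random graph with dependent edges is the random geometric graph. In dimension $d$ and at constant density, it is far from $G(n,p)$ in total variation whenever $d\ll n^3$ \cite{BDER16}. Bangachev and Bresler \cite{BB24}, improving on \cite{LMSY22}, showed that for $d\ge n\,\mathrm{polylog}(n)$ it can be sandwiched between two \ER\ graphs of nearly the same density. In their coupling the added edges depend on the smaller graph, so the coupling does not by itself preserve a planted clique. We know of no earlier reduction between the two planted problems, in either direction, for $d\ll n^3$.

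In this paper we use reductions that do not look at the input. To remove dependence from a noise vector $X$, we add an independent vector $Y$ whose correlations cancel those of $X$. For graphs, we take the union with an independent graph. Such a map commutes with planting, so only a statement about the noise has to be proved. An exact version of this idea is impossible: by Cram\'er's theorem, $X+Y$ can be Gaussian only if $X$ is. We show that it works very generally once an inverse polynomial error in total variation is allowed.

\subsection{The Problems We Consider}

\paragraph{Reductions in Total Variation}
Write $U\approx_\delta U'$ when the laws of $U$ and $U'$ are within total variation distance $\delta$. A \emph{reduction} between two planted models is a randomized polynomial-time map that sends the null and planted distributions of the first to within $o(1)$ of those of the second. Ours keep the hidden signal unchanged, so they apply to recovery as well as detection. As is customary, algorithms may use real arithmetic and sample Gaussians.

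\paragraph{Planted Clique in a Random Geometric Graph}
\begin{definition}[Random Geometric Graph]
Let $\phi:[-1,1]\to[0,1]$ be measurable and efficiently computable. It may depend on $n$ and $d$. To sample $\rgg(n,d,\phi)$, draw $v_1,\dots,v_n$ independently and uniformly from the unit sphere of $\R^d$, and join each pair $i,j$ independently with probability $\phi(\la v_i,v_j\ra)$. The \emph{density} is $p=\E\phi(\la v_1,v_2\ra)$. We write $\rgg(n,d,p)$ for the usual model, in which $\phi$ is the indicator of an interval $[t,1]$.
\end{definition}

Let $K_S$ be the clique on a uniformly random set $S$ of $k$ vertices. The planted clique problem in an ambient random graph $G$ is to distinguish $G$ from $G\cup K_S$, or to recover $S$ from $G\cup K_S$.

\paragraph{Additive Models with Dependent Noise}
Here one observes $\lambda\theta+X\in\R^N$, where $\theta$ is a signal with an arbitrary prior, $\lambda\ge0$ is its strength, and $X$ is independent noise. The null hypothesis is $\lambda=0$. Spiked matrix models, submatrix detection and tensor PCA have this form. Throughout, $Z,Z_1,Z_2,\dots$ denote standard Gaussian vectors and $|\cdot|$ is the Euclidean norm of a vector or tensor.

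\begin{definition}[Concentrated Noise and Smooth Noise]
A sequence of random vectors $X\in\R^N$ is
\begin{itemize}
\item \emph{concentrated} if it satisfies the Poincar\'e inequality $\Var f(X)\le N^{o(1)}\,\E|\nabla f(X)|^2$ for all $C^1$ functions $f$;
\item \emph{smooth} if it has a density $e^{-V}$ with $V\in C^\infty(\R^N)$ and, for each fixed $j\ge1$, the map $x\mapsto\nabla^jV(x)$ has Lipschitz constant $\Lip(\nabla^jV)\le N^{o(1)}$ in the Euclidean norm.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:examples}
Neither property requires weak dependence. Every isotropic log-concave vector is concentrated, by Klartag's logarithmic bound \cite{Kla23} (see \cite{BKL26,BK26} for recent dimension-free bounds). So is every $O(1)$-Lipschitz image of a Gaussian. Appendix~\ref{app:trace} gives two families that are both concentrated and smooth: Gibbs measures with potential $\sum_af_a(\la w_a,x\ra)$, and the rotationally invariant matrix ensembles used in structured PCA \cite{BCMS23}, in both cases with smooth, strongly convex potentials.
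\end{remark}

\subsection{Our results}

The first theorem identifies planted clique in the random geometric graph with the classical problem.

\begin{theorem}\label{thm:rgg}
For every $\epsilon>0$ there is $\gamma>0$ such that the following holds for all fixed $c,C>0$ and all large $n$. Let $d\ge n^{1+\epsilon}$, let $\rgg(n,d,\phi)$ have density $p\in[c,1-c]$, and put $p_\pm=p\pm n^{-\gamma}$. There are random graphs $H_-$ and $H_+$, samplable in time $\mathrm{poly}(n,d)$, such that
\begin{enumerate}
\item $G(n,p_-)\cup H_-\approx_{n^{-C}}\rgg(n,d,\phi)$, and
\item $\rgg(n,d,\phi)\cup H_+\approx_{n^{-C}}G(n,p_+)$,
\end{enumerate}
where the two graphs in each union are independent. Consequently, for every $k$, planted clique in $G(n,p_-)$ reduces to planted clique in $\rgg(n,d,\phi)$, which in turn reduces to planted clique in $G(n,p_+)$.
\end{theorem}

The last sentence follows from $(G\cup K_S)\cup H=(G\cup H)\cup K_S$. The same identity covers any other structure planted by adding edges independently of the ambient graph.

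In the terminology of \cite[Section 3]{BGP23}, the two planted clique problems are therefore \emph{strongly equivalent} on the region $0<p<1$, $\log_nd>1$, with no restriction on $k$. In particular, the planted clique conjecture at any constant density below $p$ implies hardness in $\rgg(n,d,p)$ for $k=o(\sqrt n)$. In the other direction, algorithms for the \ER\ problem transfer to the geometric one.

Just below $d=n$ the picture is different, by an elementary argument.

\begin{theorem}\label{thm:low}
Fix $p\in(0,1)$. Suppose that $d\to\infty$ with $d=o(n/\log n)$, and $k\to\infty$ with $k\le\sqrt n$. Then a polynomial-time algorithm detects and exactly recovers a planted clique of size $k$ in $\rgg(n,d,p)$ with probability $1-o(1)$.
\end{theorem}

Under the planted clique conjecture, the computational gap thus appears at $d=n^{1+o(1)}$, although the geometry remains detectable up to $d\approx n^3$. The algorithm counts common neighbors. This statistic was used for planted cliques in fixed dimension by Avrachenkov, Bobu, Litvak and Michielan \cite{ABLM25}.

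\paragraph{Universality for Additive Noise}
The method behind Theorem~\ref{thm:rgg} gives a general theorem that assumes no symmetry or structure of the noise.

\begin{theorem}\label{thm:additive}
Fix $\epsilon,C>0$, let $X\in\R^N$, and let $N$ be large.
\begin{enumerate}
\item If $X$ is smooth, there is $Y_-$ independent of $Z$ such that $N^{-\epsilon}Z+Y_-\approx_{N^{-C}}X$. It can be sampled in polynomial time from one copy of $X$ and evaluations of $\nabla V$.
\item If $X$ is concentrated, there is $Y_+$ independent of $X$ such that $X+Y_+\approx_{N^{-C}}N^{\epsilon}Z$. It can be sampled in polynomial time from $N^{O(1)}$ independent copies of $X$.
\end{enumerate}
\end{theorem}

If $X$ has both properties and can be sampled, then for every signal $\theta$ and every $\lambda$ we obtain reductions
\[
\lambda N^{\epsilon}\theta+Z\ \longrightarrow\ \lambda\theta+X\ \longrightarrow\ \lambda N^{-\epsilon}\theta+Z .
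\]
So, as a function of $\log_N\lambda$, the easy, hard and impossible regions for noise $X$ are those for Gaussian noise, apart from their boundaries. Part 1 alone extends lower bounds for additive Gaussian models, such as those in \cite{MW15,BBH18,BB20}, to all smooth noise. Part 2 alone says that no concentrated noise is harder than Gaussian noise, up to the factor $N^\epsilon$.

\begin{remark}
Adding only Gaussian noise does not prove Part 2. If $X$ has i.i.d.\ skewed coordinates, the sum of cubes distinguishes $X+\sigma Z$ from a Gaussian whenever $\sigma\ll N^{1/6}$. Stability of Cram\'er's theorem has a long history; see \cite{BCG15}. The closest analogue of Part 2 that we know is its failure in free probability, where Bercovici and Voiculescu \cite{BV95} found non-semicircular summands of the semicircle law.
\end{remark}

We do not treat sparse graphs, the window $n/\log n\le d\le n^{1+o(1)}$, or the triangle model of \cite{BGP23}. The degree of the polynomial running times depends on $\epsilon$ and $C$.

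\section{General Result and Application to RGG}\label{sec:general}

We state two propositions about sums of random vectors and derive Theorems~\ref{thm:rgg} and~\ref{thm:additive} from them. The propositions are proved in Sections~\ref{sec:reverse} and~\ref{sec:forward}.

We write $a\lesssim b$ for $a\le N^{o(1)}b$. The $o(1)$ depends only on fixed parameters, such as degrees and exponents, and on the $o(1)$ terms in the hypotheses. We write $\|U\|_q=(\E|U|^q)^{1/q}$. The symbol $\approx$ means total variation distance $O(N^{-C})$, where $C$ is an arbitrary fixed constant. We increase $C$ without comment when chaining approximations, and $N$ is always large.

\subsection{Reductions by Adding Independent Noise}

We need a form of the Poincar\'e inequality that allows for polynomial maps of Gaussians.

\begin{definition}[Scale and Regularity]
A random vector $X$ with finite moments has \emph{scale $\rho$} if, for each fixed $q\in\{2,4,8,\dots\}$,
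\[
\|g(X)-\E g(X)\|_q\lesssim\rho\,\|\nabla g(X)\|_{2q},
\]
uniformly over $C^1$ maps $g$ into any Euclidean space whose gradient grows at most polynomially.

Let $\xi$ be a standard Gaussian vector and let $T$ be locally Lipschitz with polynomially growing gradient. We call $T(\xi)$ \emph{$\rho$-regular} if $\big\|\,\|\nabla T(\xi)\|_{\op}\big\|_q\lesssim\rho$ for each fixed $q$.
\end{definition}

By Lemma~\ref{lem:scale}, concentrated vectors have scale $1$ and $\rho$-regular vectors have scale $\rho$.

\begin{proposition}[Cancelling Dependence]\label{prop:cancel}
Fix $\epsilon>0$. Let $X\in\R^N$ have scale $\rho$, and let $\sigma\ge N^\epsilon\rho$. There is $Y$ independent of $X$, with scale $\sigma$ and mean $-\E X$, such that $X+Y\approx\sigma Z$. Given $\sigma$ and $N^{O(1)}$ independent copies of $X$, one can sample $Y$ up to total variation $N^{-C}$ in polynomial time.
\end{proposition}

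\begin{proposition}[Extracting a Gaussian]\label{prop:extract}
Fix $\gamma>0$ and put $\eta=N^{-\gamma}$, $b=N^{-\gamma^2/(4\gamma+2)}$ and $\tau=\sqrt{1-b^2}$. Let $X\in\R^N$ have density proportional to $\exp(-|x|^2/2-W(x))$, where $W\in C^\infty$ and
\begin{equation}\label{eq:W}
\Lip(\nabla^jW)\lesssim\eta^j\qquad\text{for each fixed }j\ge1 .
\end{equation}
There is a polynomial map $T$ of bounded degree such that $T(Z_2)$ is $b$-regular, $|\E T(Z_2)-\E X|\le1$, and
\[
X\approx\tau Z_1+T(Z_2)
\]
for independent $Z_1,Z_2$. Given $N^{O(1)}$ independent copies of $X$, such a $T$ can be computed in polynomial time with probability $1-N^{-C}$.
\end{proposition}

The vector $X$ in Proposition~\ref{prop:extract} need not be close to any Gaussian in total variation.

\paragraph{Main Ideas}
Both propositions are proved by matching a \emph{constant} number of moments. There are three steps.

First, we measure a cumulant tensor by the largest operator norm of its flattenings. A Poincar\'e inequality bounds this norm with no factor of the dimension (Lemma~\ref{lem:cumulants}).

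Second, any tensors that are small in this norm can be added to the cumulants of a Gaussian by applying a polynomial map close to the identity (Lemma~\ref{lem:prescribe}). Cumulants add under independent sums, so we can build $Y$ whose cumulants cancel those of $X$.

Third, suppose that a vector is the sum of a Gaussian and an independent part of scale $N^{-\epsilon}$. Then its moments up to a constant order determine its score function to accuracy $N^{-C}$ (Lemma~\ref{lem:score}). This turns equality of moments into closeness in total variation.

\subsection{Applying the Propositions to Additive Noise}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Part 2 is Proposition~\ref{prop:cancel} with $\rho=1$. For Part 1 we split the law of $X$ into the posteriors of a Gaussian channel, as in stochastic localization \cite{Eld13}.

Put $t=2N^{-\epsilon}$ and $R=X+tZ_0$. Given $R=y$, the vector $(X-y)/t$ has density proportional to $\exp(-|x|^2/2-W(x))$ with $W(x)=V(y+tx)$. Here $\Lip(\nabla^jW)=t^{j+1}\Lip(\nabla^jV)\lesssim N^{-\epsilon j}$, uniformly in $y$. Proposition~\ref{prop:extract} gives a map $T_y$, with a value of $\tau$ that does not depend on $y$. Averaging over $y$ gives
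\[
X\approx t\tau Z_1+\big(R+tT_R(Z_2)\big),
\]
with $R,Z_1,Z_2$ independent. Since $t\tau\ge N^{-\epsilon}$, we may take $Y_-=R+tT_R(Z_2)+\sqrt{t^2\tau^2-N^{-2\epsilon}}\,Z_3$.

To compute $T_R$ we need samples from the rescaled posterior. Its potential has Hessian between $I/2$ and $3I/2$. Langevin Monte Carlo, started at the mode, samples it to accuracy $\delta$ in time $\mathrm{poly}(N,1/\delta)$ \cite{Dal17}. Gradient descent finds the mode in $O(\log(N+|\nabla V(R)|))$ steps, and $\E|\nabla V(X)|^2\le N\Lip(\nabla V)$ by integration by parts.
\end{proof}

\subsection{From Sums of Vectors to Unions of Graphs}

For $\Pi\in[0,1]^{\binom{[n]}2}$, let $\G(\Pi)$ be the graph that, given $\Pi$, contains each edge $e$ independently with probability $\Pi_e$. The next theorem applies to any latent-variable graph whose vector of edge probabilities has small scale. Here $N=\binom n2$.

\begin{theorem}\label{thm:latent}
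Fix $0<\gamma<\epsilon$ and $c>0$. Let $\Pi$ have scale $n^{-\epsilon}$, and let $0\le p_-<p_+\le1-c$ satisfy $p_-+n^{-\gamma}\le\E\Pi_e\le p_+-n^{-\gamma}$ for every $e$. There are random graphs $H_\pm$, samplable in polynomial time from independent copies of $\Pi$, such that the independent unions satisfy
\[
G(n,p_-)\cup H_-\approx\G(\Pi)\qquad\text{and}\qquad\G(\Pi)\cup H_+\approx G(n,p_+).
\]
\end{theorem}

\begin{proof}
Each coordinate of a vector of scale $\rho$ is within $N^{o(1)}\rho$ of its mean in every fixed $L^q$. By Markov's inequality, all $\Pi_e$ lie in $[p_-,p_+]$ with probability $1-n^{-\omega(1)}$.

Let $H_-$ have conditional edge probabilities $(\Pi_e-p_-)_+/(1-p_-)$. Its union with $G(n,p_-)$ has conditional edge probabilities $\max\{\Pi_e,p_-\}$. This proves the first claim.

For the second, let $\mathsf P(v)$ be the graph with independent edges of probability $1-e^{-(v_e)_+}$. For vectors $v,v'\ge0$, the independent union $\mathsf P(v)\cup\mathsf P(v')$ has the law of $\mathsf P(v+v')$. Let $\ell(x)=-\log(1-x)$ on $[0,p_+]$, and extend $\ell$ affinely to a $C^1$ function on $\R$. Then $1\le\ell'\le1/c$. The vector $\Lambda=(\ell(\Pi_e))_e$ is nonnegative, has scale $n^{-\epsilon}$, and satisfies $\G(\Pi)\approx\mathsf P(\Lambda)$.

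Apply Proposition~\ref{prop:cancel} to $\Lambda$ with $\sigma=n^{-(\gamma+\epsilon)/2}$ to obtain $Y$. Define
\[
\lambda=\ell(p_+)+\sigma^2/2,\qquad\Lambda'=\lambda\mathbf 1+Y,\qquad H_+=\mathsf P(\Lambda').
\]
We have $\E\Lambda_e\le\ell(\E\Pi_e)+n^{-\epsilon+o(1)}\le\ell(p_+)-n^{-\gamma}/2$, so $\E\Lambda'_e\ge n^{-\gamma}/2$. Since $Y$ has scale $\sigma$, it follows that $\Lambda'\ge0$ with probability $1-n^{-\omega(1)}$. By data processing,
\[
\G(\Pi)\cup H_+\approx\mathsf P(\Lambda+\Lambda')\approx\mathsf P(\lambda\mathbf 1+\sigma Z).
\]
The last graph has i.i.d.\ edges. Because $\lambda/\sigma\ge n^{(\epsilon-\gamma)/2}$, their probability is $1-e^{-\lambda+\sigma^2/2}+n^{-\omega(1)}=p_++n^{-\omega(1)}$.
\end{proof}

\subsection{Applying Theorem~\ref{thm:latent} to Random Geometric Graphs}

The usual latent representation of the geometric graph cannot be used in Theorem~\ref{thm:latent}: in $\rgg(n,d,p)$ every conditional edge probability is $0$ or $1$. We construct another representation from the Wishart matrix.

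Equip the symmetric $n\times n$ matrices with the inner product $\frac12\tr(AB)$, and let $N=n(n+1)/2$. The standard Gaussian on this space is the GOE. Its entries on and above the diagonal are independent, and those above the diagonal have variance $1$. Let $\Gamma$ be an $n\times d$ matrix with independent standard Gaussian entries, and put $M=(\Gamma\Gamma^\top-dI)/\sqrt d$. The following lemma is proved in Appendix~\ref{app:wishart}.

\begin{lemma}\label{lem:wishart}
If $d\ge n^{1+\epsilon}$, there is a random symmetric matrix $\widetilde M$ with $\TV(M,\widetilde M)\le e^{-\Omega(n)}$ that satisfies the hypothesis of Proposition~\ref{prop:extract} with $\gamma=\epsilon/8$. Its mean is a multiple of $I$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rgg}]
By Lemma~\ref{lem:wishart} and Proposition~\ref{prop:extract},
\begin{equation}\label{eq:wishart-split}
M\approx X:=\tau Z_1+Y,\qquad Y=T(Z_2),
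\end{equation}
where $Y$ is $b$-regular and its off-diagonal entries have mean at most $1$ in absolute value. Polynomially many samples of $M$ can stand in for samples of $\widetilde M$, so $T$ is efficiently computable. We condition on a successful computation of $T$.

Extend $\phi$ by zero to $\R$. Fix a smooth $\alpha:\R\to[1/2,2]$ with bounded derivative that equals $(1+x)^{-1/2}$ for $|x|\le1/2$. From a symmetric matrix $A$, form a graph by joining $i,j$ independently with probability
\[
\phi\big(\alpha_i\alpha_jA_{ij}/\sqrt d\big),\qquad\alpha_i=\alpha(A_{ii}/\sqrt d).
\]
For $A=M$, with probability $1-e^{-\Omega(d)}$ all arguments of $\phi$ are the inner products of the normalized rows of $\Gamma$. So this graph is $\approx\rgg(n,d,\phi)$.

Now take $A=X$. Given $Y$ and the diagonal of $Z_1$, the edges are independent, with probabilities
\[
\Pi_{ij}=F(\alpha_i\alpha_j,Y_{ij}),\qquad F(a,y)=\E_{\zeta\sim N(0,1)}\,\phi\big(a(\tau\zeta+y)/\sqrt d\big).
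\]
Thus $\G(\Pi)\approx\rgg(n,d,\phi)$, and in particular $\E\Pi_e=p+O(N^{-C})$.

Differentiating the density of $N(ay,a^2\tau^2)$ shows that $F$ is smooth, with $|\partial_yF|=O(1)$ and $|\partial_aF|=O(1+|y|)$ for $a\in[1/4,4]$. Hence, under an infinitesimal change of $(Z_1,Z_2)$,
\[
|\mathrm d\Pi_{ij}|\le O(1)\,|\mathrm dY_{ij}|+O(1+|Y_{ij}|)\,\frac{|\mathrm dX_{ii}|+|\mathrm dX_{jj}|}{\sqrt d}.
\]
Square and sum over $i<j$. Each diagonal entry occurs $n-1$ times, so
\[
\|\nabla\Pi\|_{\op}\le O(1)\,\|\nabla T\|_{\op}+O\Big(\sqrt{n/d}\Big)\Big(1+\max_{i<j}|Y_{ij}|\Big)\big(1+\|\nabla T\|_{\op}\big).
\]
Each $Y_{ij}$ with $i<j$ has $L^q$ norm $\lesssim1$ for every fixed $q$, and therefore so does their maximum. By H\"older's inequality, $\Pi$ is $(b+\sqrt{n/d})$-regular. So it has scale $n^{-\epsilon'}$ for some $\epsilon'>0$ depending only on $\epsilon$.

Theorem~\ref{thm:latent} with exponents $\epsilon'/2<\epsilon'$ now gives the result for $\gamma=\epsilon'/3$. The algorithm needs copies of $\Pi$ only to inverse polynomial accuracy, and $F$ can be evaluated to that accuracy by averaging over samples of $\zeta$.
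\end{proof}

\begin{remark}
Applying Proposition~\ref{prop:cancel} to $Y$ in \eqref{eq:wishart-split} gives an independent $Y'$ with $M+Y'\approx(1+o(1))Z$. So for $d\ge n^{1+\epsilon}$, additive Wishart noise and additive GOE noise are equivalent for every signal, with only a factor $1+o(1)$ lost in signal strength.
\end{remark}

\section{Preliminaries}

\subsection{Vectors of Small Scale}

Part (d) below is the usual iteration of a Poincar\'e inequality; compare \cite{AW15}.

\begin{lemma}\label{lem:scale}
\begin{enumerate}
\item[(a)] If $\Var f(X)\le\rho^2\E|\nabla f(X)|^2$ for all $C^1$ functions $f$, then $X$ has scale $\rho$.
\item[(b)] A $\rho$-regular vector has scale $\rho$.
\item[(c)] Having scale $\rho$ is preserved by $C^1$ maps with Lipschitz constant $O(1)$, and by the sum of two independent vectors.
\item[(d)] If $X$ has scale $\rho$, $D\ge1$ is fixed, and $u$ is a smooth vector-valued map, then
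\[
\|u(X)\|_2\lesssim\sum_{j=0}^{D-1}\rho^j\,|\E\nabla^ju(X)|+\rho^D\sup_x|\nabla^Du(x)| ,
\]
provided that the supremum is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A Poincar\'e inequality implies exponential tails, so all moments are finite. Suppose $\E g(X)=0$. Summing the inequality over coordinates gives $\|g\|_2\le\rho\|\nabla g\|_2$. For $q\ge4$, apply it to $|g|^{q/2}$ and use H\"older's inequality:
\[
\|g\|_q^q\le\|g\|_{q/2}^q+(q\rho/2)^2\|g\|_q^{q-2}\|\nabla g\|_q^2 .
\]
Hence $\|g\|_q^2\le\|g\|_{q/2}^2+(q\rho/2)^2\|\nabla g\|_q^2$. By induction over powers of two, $\|g\|_q\le q\rho\|\nabla g\|_q$.

(b) For a standard Gaussian the last bound holds with $\rho=1$, and it extends to locally Lipschitz maps by mollification. Apply it to $g\circ T$, and use $|\nabla(g\circ T)|\le|\nabla g(T)|\,\|\nabla T\|_{\op}$ and H\"older's inequality.

(c) The first claim is the chain rule. For the second, write $g(X+X')-\E g(X+X')$ as the sum of $g(X+X')-\E_Xg(X+X')$ and $\E_Xg(X+X')-\E g(X+X')$. Apply the definition in $X$ to the first term and in $X'$ to the second, and use Jensen's inequality.

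(d) Iterate $\|\nabla^ju(X)\|_q\lesssim|\E\nabla^ju(X)|+\rho\|\nabla^{j+1}u(X)\|_{2q}$.
\end{proof}

In particular, a vector $X\in\R^N$ of scale $\rho$ satisfies $\|X-\E X\|_2\lesssim\rho\sqrt N$.

\subsection{Appell Tensors and Cumulants}

Let $\kappa(U_1,\dots,U_m)$ be the joint cumulant tensor of random vectors $U_1,\dots,U_m$. It is multilinear. Put $\kappa_m(X)=\kappa(X,\dots,X)$. A \emph{flattening} of an $m$-tensor, $m\ge2$, is the matrix obtained by splitting its indices into two nonempty groups. Let $\|A\|_\flat$ be the largest operator norm of a flattening of $A$. Note that $\|A\|_\flat\le|A|$.

Let $K(\theta)=\log\E e^{\la\theta,X\ra}$, as a formal power series. The \emph{Appell tensors} $P_a$ of $X$ are the symmetric tensor-valued polynomials defined by
\[
e^{\la\theta,x\ra-K(\theta)}=\sum_{a\ge0}\frac1{a!}\la P_a(x),\theta^{\otimes a}\ra .
\]
For a standard Gaussian they are the Hermite tensors $\He_a$. Write $A[P]$ for the contraction of $P$ with the last indices of $A$. The definition gives $\E P_a(X)=0$ for $a\ge1$, and $\nabla(A[P_a])=a\,A[P_{a-1}]$ when $A$ is symmetric in the contracted indices. We record a consequence.

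\begin{fact}\label{fact:poly}
For any symmetric tensors $c_0,\dots,c_{D-1}$, the polynomial $h=\sum_{j<D}c_j[P_j]/j!$ satisfies $\E\nabla^jh(X)=c_j$ for all $j<D$. This applies coordinatewise to vector-valued $h$.
\end{fact}

Bounds of the following kind on Appell tensors and cumulants also appear in recent work on the KLS conjecture \cite{BKL26,BK26}. We need only fixed orders, where the proof is short.

\begin{lemma}\label{lem:cumulants}
Fix $m\ge2$.
\begin{enumerate}
\item[(a)] If $X$ has scale $\rho$, then $\|\kappa_m(X)\|_\flat\lesssim\rho^m$.
\item[(b)] If $U_1,\dots,U_m$ are functions of one Gaussian vector and $U_i$ is $\rho_i$-regular, then
\[
\|\kappa(U_1,\dots,U_m)\|_\flat\lesssim\prod_{i=1}^m\rho_i\qquad\text{and}\qquad|\kappa(U_1,\dots,U_m)|\lesssim\|U_1-\E U_1\|_2\prod_{i=2}^m\rho_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ be a symmetric $a$-tensor and $u=\la A,P_a\ra$. Then $\E\nabla^ju(X)=0$ for $j<a$, and $\nabla^au=a!A$. By Lemma~\ref{lem:scale}(d),
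\begin{equation}\label{eq:appell}
\|\la A,P_a(X)\ra\|_2\lesssim\rho^a|A| .
\end{equation}
This holds for every $A$, since symmetrizing does not increase $|A|$.

The expected product of the generating functions at $\theta$ and $\theta'$ is $\exp(K(\theta+\theta')-K(\theta)-K(\theta'))$. Comparing coefficients gives, for $a,a'\ge1$,
\[
\E\,[P_a(X)\otimes P_{a'}(X)]=\sum_\pi\bigotimes_{I\in\pi}\kappa_{|I|}(X),
\]
where $\pi$ ranges over partitions of the $a+a'$ indices in which every block meets both groups. View both sides as matrices between the two groups. By \eqref{eq:appell} and Cauchy--Schwarz, the left side has operator norm $\lesssim\rho^{a+a'}$. A partition with at least two blocks contributes a tensor product of flattenings of lower cumulants, which has norm $\lesssim\rho^{a+a'}$ by induction. The remaining term is the required flattening of $\kappa_{a+a'}(X)$.

(b) The concatenation $X=(U_i/\rho_i)_{i\le m}$ is $1$-regular, so it has scale $1$. The tensor $\kappa(U_1,\dots,U_m)/\prod_i\rho_i$ is a block of $\kappa_m(X)$, which gives the first bound. For a scalar variable $U$, differentiating $\log\E e^{sU+\la\theta,X\ra}$ at $s=0$ gives
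\begin{equation}\label{eq:mixed}
\kappa(U,X,\dots,X)=\E\,[(U-\E U)\,P_{m-1}(X)].
\end{equation}
By \eqref{eq:appell} and duality, this tensor has Euclidean norm $\lesssim\|U-\E U\|_2$. Square and sum over the coordinates $U$ of $U_1$ to get the second bound.
\end{proof}

\subsection{Transport and Total Variation}

We use two published results.

\begin{fact}[Caffarelli \cite{Caf00}; see \cite{CP23}]\label{fact:caff}
Let $e^{-V_1}$ and $e^{-V_2}$ be smooth probability densities on $\R^N$ with $\nabla^2V_1\preceq\beta I$ and $\nabla^2V_2\succeq\alpha I$, where $\alpha>0$. The Brenier map from the first to the second, which is the gradient of a convex function, is $\sqrt{\beta/\alpha}$-Lipschitz.
\end{fact}

\begin{fact}[Pisier \cite{Pis86}]\label{fact:pisier}
If $f$ is locally Lipschitz and $f(Z)$ is integrable, then $\E|f(Z)-\E f(Z)|\le\sqrt{\pi/2}\,\E|\nabla f(Z)|$.
\end{fact}

If $X$ has a smooth positive density $f_X$, its \emph{score} is $\sco_X=\nabla\log f_X$.

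\begin{lemma}\label{lem:tv}
\begin{enumerate}
\item[(a)] Let $X$ have density proportional to $\exp(-|x|^2/2-W(x))$, with $W$ smooth and $\omega:=\Lip(\nabla W)\le1/2$. Then $X$ has the law of $Z+\Delta(Z)$ for an $\omega$-Lipschitz map $\Delta$.
\item[(b)] For such $X$ and any $X'$ with a smooth positive density, $\TV(X,X')\le2\,\E|\sco_{X'}(X')-\sco_X(X')|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:caff} to the Brenier map $\nabla\psi$ from $Z$ to $X$ and to its inverse. This gives $(1+\omega)^{-1/2}I\preceq\nabla^2\psi\preceq(1-\omega)^{-1/2}I$, which implies (a).

Let $f=f_{X'}/f_X$. The map $\nabla\psi$ is $3/2$-Lipschitz, so Fact~\ref{fact:pisier} applied to $f\circ\nabla\psi$ gives $\E|f(X)-1|\le2\,\E|\nabla f(X)|$. The left side is $2\TV(X,X')$, and $\E|\nabla f(X)|=\E|\sco_{X'}(X')-\sco_X(X')|$.
\end{proof}

\section{Properties of Polynomial Perturbations of a Gaussian}

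\subsection{Prescribing the Cumulants}

Fix $D\ge2$. For a tuple $A=(A_2,\dots,A_D)$, where $A_j$ is a symmetric $j$-tensor over $\R^N$, put $\|A\|=\max_j\|A_j\|_\flat$ and
\[
S_A(z)=\sum_{j=2}^D\frac1{j!}\,A_j[\He_{j-1}(z)]\in\R^N .
\]
The vector $S_A(Z)$ is centered and linear in $A$. The map $z\mapsto z+S_A(z)$ is a multivariate Cornish--Fisher transformation \cite{CF38}. We need to control it in high dimension. The next lemma is a standard bound for matrix-valued Gaussian chaos \cite{HP93}, whose proof we include.

\begin{lemma}\label{lem:chaos}
$S_A(Z)$ is $\|A\|$-regular, uniformly in $A$.
\end{lemma}

\begin{proof}
The Jacobian of $S_A$ is a linear combination, with coefficients at most $1$, of the symmetric matrices $Q=A_j[\He_{j-2}(Z)]$. Each copy of $A_j$ in the matrix power $Q^{2q}$ has a row index, a column index and $j-2$ Gaussian indices. By Wick's formula, $\E Q^{2q}$ is a sum over pairings of the Gaussian indices in which no pair lies within a single copy.

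Fix a pairing and read the $2q$ copies in order. Regard the row index of a copy, and its indices paired with earlier copies, as inputs. Regard the column index, and its indices paired with later copies, as outputs. Both groups are nonempty. Up to permutations of tensor factors, the term is then a composition of $2q$ operators, each a flattening of $A_j$ tensored with an identity. So its operator norm is at most $\|A\|^{2q}$.

It follows that $\E\|Q\|_{\op}^{2q}\le\tr\E Q^{2q}\le C_{j,q}N\|A\|^{2q}$. Since $q$ is arbitrary, every fixed $L^q$ norm of $\|Q\|_{\op}$ is at most $N^{o(1)}\|A\|$.
\end{proof}

In the next two lemmas, $\eta=N^{-\gamma}$ for a fixed $\gamma>0$. All random vectors are functions of one standard Gaussian vector $\xi$, and $Z\in\R^N$ is an orthogonal projection of $\xi$.

\begin{lemma}[Prescribing Cumulants]\label{lem:prescribe}
Let $\Delta\in\R^N$ be centered and $\eta$-regular, and let $B=(B_2,\dots,B_D)$ be symmetric tensors with $\|B\|\lesssim\eta$. There is exactly one $A$ with $\|A\|\le\sqrt\eta$ such that
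\[
\kappa_m\big(Z+\Delta+S_A(Z)\big)=\kappa_m(Z)+B_m\qquad(2\le m\le D).
\]
It is the fixed point of a $\frac12$-contraction $A\mapsto B-\mathcal R(A)$, where $\mathcal R$ does not depend on $B$.
\end{lemma}

\begin{proof}
Expand the left side by multilinearity. By \eqref{eq:mixed} and Gaussian integration by parts,
\[
\kappa(S_A(Z),Z,\dots,Z)=\E\nabla^{m-1}S_A(Z)=A_m/m .
\]
So the $m$ terms with one argument $S_A(Z)$ and all other arguments $Z$ sum to $A_m$. Define $\mathcal R$ by
\[
\kappa_m\big(Z+\Delta+S_A(Z)\big)=\kappa_m(Z)+A_m+\mathcal R_m(A).
\]
The tensor $\mathcal R_m(A)$ is symmetric. Each of its terms has an argument $\Delta$, or at least two arguments $S_A(Z)$. Lemmas~\ref{lem:cumulants}(b) and~\ref{lem:chaos} give $\|\mathcal R(0)\|\lesssim\eta$.

For $\|A\|,\|A'\|\le\sqrt\eta$, telescope the difference $\mathcal R(A)-\mathcal R(A')$. Each resulting term has one argument $S_{A-A'}(Z)$ and another that is $\sqrt\eta$-regular. Hence
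\[
\|\mathcal R(A)-\mathcal R(A')\|\lesssim\sqrt\eta\,\|A-A'\| .
\]
For large $N$, the map $A\mapsto B-\mathcal R(A)$ is therefore a $\frac12$-contraction of the ball $\|A\|\le\sqrt\eta$ into itself.
\end{proof}

\begin{remark}[Computing $A$]\label{rem:compute}
When $\Delta=0$, Wick's formula evaluates $\mathcal R$ in time $N^{O(1)}$, and $O(\log N)$ iterations find $A$ to any inverse polynomial accuracy. An error $\delta$ in $B$ changes $A$ by at most $2\delta$. This changes $S_A(Z)$ by $\lesssim\delta\sqrt N$ in $L^2$.

In our applications $B$ is computed from the cumulants of a vector of scale at most $1$. The coordinates of such a vector have central moments $N^{o(1)}$. By Chebyshev's inequality, $N^{O(1)}$ samples estimate its mean and cumulants with inverse polynomial error and failure probability. Finally, $\TV(\tau Z+y,\tau Z+y')\le|y-y'|$ for $\tau\ge1/2$. So after independent noise $\tau Z$ is added, all these errors cost at most $N^{-C}$ in total variation.
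\end{remark}

\subsection{Moments Determine Smooth Statistics}

\begin{lemma}\label{lem:path}
Let $\Delta_0,\Delta_1$ be centered and $\eta$-regular. Suppose that $Z+\Delta_0$ and $Z+\Delta_1$ have the same moments up to order $D\ge2$. Then every smooth vector-valued $F$ with bounded $D$th derivative satisfies
\[
|\E F(Z+\Delta_0)-\E F(Z+\Delta_1)|\lesssim\sqrt N\,\sup_x|\nabla^DF(x)| .
\]
\end{lemma}

\begin{proof}
We join the two vectors by a path along which the moments are constant. Let $B_m=\kappa_m(Z+\Delta_0)-\kappa_m(Z)$. By Lemma~\ref{lem:cumulants}(b), $\|B\|\lesssim\eta$. For $t\in[0,1]$, apply Lemma~\ref{lem:prescribe} to $B$ and $\Delta_t=(1-t)\Delta_0+t\Delta_1$. This gives a map $\mathcal R_t$ and a fixed point $A(t)$. By uniqueness, $A(0)=A(1)=0$.

Lemma~\ref{lem:cumulants}(b) also gives $\|\mathcal R_t(A)-\mathcal R_{t'}(A)\|\lesssim\eta|t-t'|$ on the ball $\|A\|\le\sqrt\eta$. By the contraction property, $t\mapsto A(t)$ is $1$-Lipschitz.

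The vectors $X_t=Z+\Delta_t+S_{A(t)}(Z)$ are $1$-regular and share their moments up to order $D$. For almost every $t$, the velocity $\dot X_t=\Delta_1-\Delta_0+S_{\dot A(t)}(Z)$ is centered and $1$-regular, so $\|\dot X_t\|_2\lesssim\sqrt N$.

Fix such a $t$. By Fact~\ref{fact:poly}, choose a polynomial $h$ of degree less than $D$ with $\E\nabla^j(F-h)(X_t)=0$ for $j<D$. The expectation of $h$ is constant along the path. Therefore
\[
\Big|\frac{d}{dt}\E F(X_t)\Big|=\big|\E\,[\nabla(F-h)(X_t)\,\dot X_t]\big|\le\|\nabla(F-h)(X_t)\|_2\,\|\dot X_t\|_2\lesssim\sqrt N\sup|\nabla^DF| ,
\]
where the last step is Lemma~\ref{lem:scale}(d) applied to $\nabla(F-h)$. Integrate over $t$.
\end{proof}

\section{Reverse Map Removes Dependence}\label{sec:reverse}

\subsection{Moments Determine the Score}

The score of $X$ is characterized by the identity $\E[\dv h(X)+\la\sco_X(X),h(X)\ra]=0$ for all test fields $h$. The following lemma is the main step of the paper. It shows that, for a Gaussian plus a vector of small scale, polynomial test fields of bounded degree suffice.

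\begin{lemma}[Score Lemma]\label{lem:score}
Fix integers $1\le r<D$. Let $X=\tau Z+Y\in\R^N$, where $\tau\in[1/2,1]$ and $Y$ is independent of $Z$ and has scale $b\le1$. Let $s:\R^N\to\R^N$ be a polynomial of degree at most $r$. Suppose that
\begin{equation}\label{eq:stein}
\big|\E\,[\dv h(X)+\la s(X),h(X)\ra]\big|\le\delta\,\|h(X)\|_2
\end{equation}
for all polynomials $h:\R^N\to\R^N$ of degree less than $D$. Then
\[
\E|\sco_X(X)-s(X)|\lesssim\delta+b^{D-r}\big(\sqrt N+\|s(X)\|_2\big).
\]
\end{lemma}

\begin{proof}
Put $\Psi=Z/\tau+s(X)$. Differentiating the density of $X$ gives $\sco_X(X)=-\E[Z/\tau\mid X]$. Hence
\[
\E|\sco_X(X)-s(X)|=\sup_g\,\E\la\Psi,g(X)\ra ,
\]
where the supremum is over measurable $g:\R^N\to\R^N$ with $|g|\le1$. Fix such a $g$.

For a map $u$ of polynomial growth, write $\bar u(y)=\E u(\tau Z+y)$. By Gaussian integration by parts, the degree-$j$ Hermite component of $z\mapsto u(\tau z+y)$ has squared $L^2$ norm
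\begin{equation}\label{eq:parseval}
\tau^{2j}\,|\nabla^j\bar u(y)|^2/j! .
\end{equation}
In particular $|\nabla^j\bar g(y)|\le2^j\sqrt{j!}$ for all $j$ and $y$. This bound does not involve the dimension.

By Fact~\ref{fact:poly}, choose a polynomial $h$ of degree less than $D$ with $\E\nabla^jh(X)=\E\nabla^j\bar g(Y)$ for $j<D$. We bound the contributions of $h$ and of $u=g-h$ separately.

The vector $X$ has scale $1$ by Lemma~\ref{lem:scale}(c), so $\|h(X)\|_2\lesssim1$ by Lemma~\ref{lem:scale}(d). Integrating by parts in $Z$ and using \eqref{eq:stein},
\[
|\E\la\Psi,h(X)\ra|=\big|\E\,[\dv h(X)+\la s(X),h(X)\ra]\big|\lesssim\delta .
\]

By the choice of $h$, we have $\E\nabla^j\bar u(Y)=0$ for $j<D$. Moreover $\nabla^D\bar u=\nabla^D\bar g$ is bounded by a constant. Lemma~\ref{lem:scale}(d), now applied to $Y$, gives
\[
\|\nabla^j\bar u(Y)\|_2\lesssim b^{D-j}\qquad(0\le j\le r).
\]
Given $Y$, the vector $\Psi$ is a polynomial in $Z$ of degree at most $r$. It is therefore orthogonal to the Hermite components of $u(\tau Z+Y)$ of degree above $r$. By \eqref{eq:parseval} and Cauchy--Schwarz,
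\[
|\E\la\Psi,u(X)\ra|\le\|\Psi\|_2\Big(\sum_{j\le r}\|\nabla^j\bar u(Y)\|_2^2\Big)^{1/2}\lesssim b^{D-r}\|\Psi\|_2 .
\]
Since $\|\Psi\|_2\le2\sqrt N+\|s(X)\|_2$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cancel}}

\begin{proof}
Rescale so that $\sigma=1$. Then $X$ has scale $N^{-\epsilon}$. Put $b=N^{-\epsilon/2}$ and $\tau=\sqrt{1-b^2}$, and fix $D\ge2$ with $\sqrt N\,b^{D-1}\le N^{-C-1}$.

Let $B_m=-b^{-m}\kappa_m(X)$ for $2\le m\le D$. By Lemma~\ref{lem:cumulants}(a), $\|B\|\lesssim N^{-\epsilon}$. Let $A$ be given by Lemma~\ref{lem:prescribe} with $\Delta=0$, and define
\[
Y=-\E X+b\big(Z_2+S_A(Z_2)\big)+\tau Z_1 ,
\]
with $X,Z_1,Z_2$ independent. Then $Y$ is $1$-regular and has mean $-\E X$.

Cumulants add under independent sums, so $X'=X+Y$ has the moments of a standard Gaussian up to order $D$. Thus \eqref{eq:stein} holds for $X'$ with $s(x)=-x$ and $\delta=0$. Also, $X'$ is the sum of $\tau Z_1$ and an independent vector of scale $b$, by Lemma~\ref{lem:scale}(c). Lemma~\ref{lem:score} with $r=1$ gives
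\[
\E|\sco_{X'}(X')+X'|\lesssim\sqrt N\,b^{D-1}.
\]
By Lemma~\ref{lem:tv}(b) with $W=0$, we conclude that $\TV(X',Z)\le N^{-C}$. Remark~\ref{rem:compute} gives the sampling algorithm.
\end{proof}

\section{Forward Map Introduces Dependence}\label{sec:forward}

We now prove Proposition~\ref{prop:extract}. Translating $X$ translates $W$ and adds an affine function to it, which does not affect \eqref{eq:W}. So we assume $\E X=0$. By Lemma~\ref{lem:tv}(a), we may write $X=Z+\Delta_0$, where $\Delta_0$ is a centered, $\eta$-regular function of $Z$. We will use that, by \eqref{eq:W},
\begin{equation}\label{eq:HS}
\sup_x|\nabla^{j+1}W(x)|\le\sqrt N\,\Lip(\nabla^jW)\lesssim\sqrt N\,\eta^j\qquad(j\ge1).
\end{equation}

\subsection{The Cumulants Decay Geometrically}

\begin{lemma}\label{lem:decay}
For each fixed $m\ge2$, we have $\|\kappa_m(X)-\kappa_m(Z)\|_\flat\lesssim b^{2m}$.
\end{lemma}

\begin{proof}
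Expanding $\kappa_m(Z+\Delta_0)$ and using Lemma~\ref{lem:cumulants}(b) gives the bound $\eta$. For large $m$ we need a second bound. Completing the square and shifting the variable of integration,
\[
\log\E e^{\la\theta,X\ra}=\tfrac12|\theta|^2+\log\E\exp\big(W(X)-W(X+\theta)\big).
\]
Differentiating $m$ times at $\theta=0$ gives
\[
\kappa_m(X)-\kappa_m(Z)=\sum_\pi(-1)^{|\pi|}\,\kappa\big(\nabla^{|I|}W(X):I\in\pi\big),
\]
where $\pi$ ranges over the partitions of $[m]$. The one-block term is $-\E\nabla^mW(X)$, whose Euclidean norm is $\lesssim\sqrt N\eta^{m-1}$ by \eqref{eq:HS}.

For the other terms, regard $\nabla^jW(X)$ as a vector. It is $\eta^j$-regular by \eqref{eq:W}. It is within $\lesssim\sqrt N\eta^j$ of its mean in $L^2$, by \eqref{eq:HS} and because $X$ has scale $1$. The second bound of Lemma~\ref{lem:cumulants}(b) shows that each of these terms has Euclidean norm $\lesssim\sqrt N\eta^m$. Altogether,
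\[
\|\kappa_m(X)-\kappa_m(Z)\|_\flat\lesssim\min\{\eta,\sqrt N\eta^{m-1}\}.
\]

Let $J=2+1/\gamma$, so that $b^2=\eta^{1/J}$ and $\sqrt N\eta^{m-1}=\eta^{m-J/2}$. If $m\le J$, then $\eta\le\eta^{m/J}$. If $m\ge J$, then $\eta^{m-J/2}\le\eta^{m/2}\le\eta^{m/J}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:extract}}

\begin{proof}
Fix $r\ge1$ with $N\eta^{r+1}\le N^{-C-1}$. Then fix $D>r$ with $\sqrt N\,b^{D-r}\le N^{-C-1}$.

\paragraph{Step 1: Matching moments.}
For $2\le m\le2D$, let $B_m=b^{-m}(\kappa_m(X)-\kappa_m(Z))$. By Lemma~\ref{lem:decay}, $\|B\|\lesssim b$. Let $A$ be given by Lemma~\ref{lem:prescribe} with $\Delta=0$ and with $2D$ in place of $D$. Put
\[
T(z)=b\,(z+S_A(z)),\qquad X'=\tau Z_1+T(Z_2).
\]
Then $T(Z_2)$ is centered and $b$-regular, and $X'$ has the same moments as $X$ up to order $2D$.

Realize $Z$ as $\tau Z_1+bZ_2$. Then $X=Z+\Delta_0$ and $X'=Z+\Delta_1$ with $\Delta_1=bS_A(Z_2)$. Both $\Delta_0$ and $\Delta_1$ are centered and $b$-regular, so Lemma~\ref{lem:path} applies to the pair $X,X'$.

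\paragraph{Step 2: One polynomial approximates $\sco_X$ under both laws.}
Recall that $\sco_X(x)=-x-\nabla W(x)$. By Fact~\ref{fact:poly}, choose a polynomial $s$ of degree at most $r$ such that $F=\sco_X-s$ satisfies $\E\nabla^jF(X)=0$ for $j\le r$. For fixed $j\ge r+1$ we have $\nabla^jF=-\nabla^{j+1}W$, so $\sup|\nabla^jF|\lesssim\sqrt N\eta^{r+1}$ by \eqref{eq:HS}. Lemma~\ref{lem:scale}(d) gives
\[
\delta:=\|F(X)\|_2\lesssim\sqrt N\eta^{r+1}.
\]
For $j\le r$, apply Lemma~\ref{lem:path} to $\nabla^jF$, with $r+1$ in place of $D$. It gives $|\E\nabla^jF(X')|\lesssim N\eta^{r+1}$. Since $X'$ has scale $1$, another use of Lemma~\ref{lem:scale}(d) gives
\begin{equation}\label{eq:FX}
\|F(X')\|_2\lesssim N\eta^{r+1}.
\end{equation}

\paragraph{Step 3: The same polynomial approximates $\sco_{X'}$.}
Let $h$ be a polynomial field of degree less than $D$. Integration by parts gives $\E[\dv h(X)+\la\sco_X(X),h(X)\ra]=0$. Therefore
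\[
\big|\E\,[\dv h(X)+\la s(X),h(X)\ra]\big|\le\delta\,\|h(X)\|_2 .
\]
The expectation and the norm here involve only moments of order at most $2D$. So the same inequality holds with $X'$ in place of $X$.

Likewise $\|s(X')\|_2=\|s(X)\|_2\le\delta+\|\sco_X(X)\|_2\lesssim\sqrt N$, because $\sco_X(X)$ is centered and $1$-regular. Lemma~\ref{lem:score} now gives
\[
\E|\sco_{X'}(X')-s(X')|\lesssim\delta+\sqrt N\,b^{D-r}.
\]

\paragraph{Putting the Pieces Together.}
Combining the last display with \eqref{eq:FX} and Lemma~\ref{lem:tv}(b),
\[
\TV(X,X')\lesssim N\eta^{r+1}+\sqrt N\,b^{D-r}\le2N^{-C-1}.
\]
For general $X$, add $\E X$ to $T$. The algorithm uses estimates of $\E X$ and $A$ as in Remark~\ref{rem:compute}. The estimated $A$ has norm at most $1$, so the resulting $T(Z_2)$ is still $b$-regular.
\end{proof}

\begin{thebibliography}{BCMS23}\small

\bibitem[ABLM25]{ABLM25} K.~Avrachenkov, A.~Bobu, N.~Litvak and R.~Michielan. Planted clique recovery in random geometric graphs. arXiv:2510.12365, 2025.

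\bibitem[AKS98]{AKS98} N.~Alon, M.~Krivelevich and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms}, 13, 1998.

\bibitem[AW15]{AW15} R.~Adamczak and P.~Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields}, 162, 2015.

\bibitem[BB20]{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.

\bibitem[BB24]{BB24} K.~Bangachev and G.~Bresler. Sandwiching random geometric graphs and Erd\H{o}s--R\'enyi with applications: sharp thresholds, robust testing, and enumeration. arXiv:2408.00995, 2024.

\bibitem[BBH18]{BBH18} M.~Brennan, G.~Bresler and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. In \emph{COLT}, 2018.

\bibitem[BBH19]{BBH19} M.~Brennan, G.~Bresler and W.~Huleihel. Universality of computational lower bounds for submatrix detection. In \emph{COLT}, 2019.

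\bibitem[BCG15]{BCG15} S.~G. Bobkov, G.~P. Chistyakov and F.~G\"otze. Regularized distributions and entropic stability of Cramer's characterization of the normal law. arXiv:1504.02961, 2015.

\bibitem[BCMS23]{BCMS23} J.~Barbier, F.~Camilli, M.~Mondelli and M.~S\'aenz. Fundamental limits in structured principal component analysis and how to reach them. \emph{Proc. Natl. Acad. Sci. USA}, 120, 2023.

\bibitem[BDER16]{BDER16} S.~Bubeck, J.~Ding, R.~Eldan and M.~Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures \& Algorithms}, 49, 2016.

\bibitem[BGP23]{BGP23} G.~Bresler, C.~Guo and Y.~Polyanskiy. Algorithmic decorrelation and planted clique in dependent random graphs: the case of extra triangles. In \emph{FOCS}, 2023.

\bibitem[BH25]{BH25} G.~Bresler and A.~Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram--Schmidt perturbation. arXiv:2503.02802, 2025.

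\bibitem[BK26]{BK26} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem[BKL26]{BKL26} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem[BR13]{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. In \emph{COLT}, 2013.

\bibitem[BV95]{BV95} H.~Bercovici and D.~Voiculescu. Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables. \emph{Probab. Theory Related Fields}, 103, 1995.

\bibitem[Caf00]{Caf00} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.}, 214, 2000.

\bibitem[CF38]{CF38} E.~A. Cornish and R.~A. Fisher. Moments and cumulants in the specification of distributions. \emph{Rev. Inst. Int. Stat.}, 5, 1938.

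\bibitem[CP23]{CP23} S.~Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math.}, 361, 2023.

\bibitem[Dal17]{Dal17} A.~S. Dalalyan. Theoretical guarantees for approximate sampling from smooth and log-concave densities. \emph{J. R. Stat. Soc. B}, 79, 2017.

\bibitem[DS01]{DS01} K.~R. Davidson and S.~J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~I, 2001.

\bibitem[Eld13]{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 23, 2013.

\bibitem[HP93]{HP93} U.~Haagerup and G.~Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.}, 71, 1993.

\bibitem[HP14]{HP14} F.~Hiai and D.~Petz. \emph{Introduction to Matrix Analysis and Applications}. Springer, 2014.

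\bibitem[Jer92]{Jer92} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 3, 1992.

\bibitem[Kla23]{Kla23} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}, 2023.

\bibitem[LBP24]{LBP24} M.~Lou, G.~Bresler and A.~Pananjady. Computationally efficient reductions between some statistical models. arXiv:2402.07717, 2024.

\bibitem[LBP25]{LBP25} M.~Lou, G.~Bresler and A.~Pananjady. Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250, 2025.

\bibitem[LMSY22]{LMSY22} S.~Liu, S.~Mohanty, T.~Schramm and E.~Yang. Testing thresholds for high-dimensional sparse random geometric graphs. In \emph{STOC}, 2022.

\bibitem[MW15]{MW15} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.}, 43, 2015.

\bibitem[Pis86]{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, 1986.

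\end{thebibliography}

\appendix

\section{Deferred Proofs}

\subsection{Trace Potentials and Examples of Smooth Noise}\label{app:trace}

\begin{lemma}\label{lem:trace}
Let $w:\R\to\R$ be smooth, and let $W(M)=\tr w(M)$ on symmetric $n\times n$ matrices. For $j\ge1$,
\[
\Lip(\nabla^jW)\le C_j\,n^{(j-1)/2}\sup|w^{(j+1)}| .
\]
\end{lemma}

\begin{proof}
Work in an eigenbasis of $M$, with eigenvalues $\lambda_1,\dots,\lambda_n$. By the Daleckii--Krein formula \cite[Chapter 3]{HP14}, $\nabla^{j+1}W(M)$ is the symmetrization of the form
\[
(\Theta^0,\dots,\Theta^j)\mapsto\sum_{i_0,\dots,i_j}c_{i_0\dots i_j}\,\Theta^0_{i_0i_1}\Theta^1_{i_1i_2}\cdots\Theta^j_{i_ji_0}.
\]
Here $c_{i_0\dots i_j}$ is $j!$ times the divided difference of $w'$ at $\lambda_{i_0},\dots,\lambda_{i_j}$. By the mean value theorem for divided differences, it is a value of $w^{(j+1)}$.

Fix any one argument to be $\Theta$. The remaining $j$ arguments together carry all of the indices $i_0,\dots,i_j$. So, as a form on all $n\times n$ matrices, the result has squared Euclidean norm at most $\sup|w^{(j+1)}|^2\,n^{j-1}\sum_{a,a'}\Theta_{aa'}^2$. Restricting to symmetric matrices and changing the normalization costs a factor depending only on $j$.
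\end{proof}

We can now verify the examples of Remark~\ref{rem:examples}. In both, the scalar functions $f$ and $f_a$ are smooth, have second derivative at least a constant $c>0$, and have derivatives of each order $j\ge2$ bounded by a constant $C_j$.

\paragraph{Invariant ensembles.}
Let $V(M)=n\tr f(M/\sqrt n)$, up to an additive constant. Lemma~\ref{lem:trace} gives $\Lip(\nabla^jV)=O(1)$. The case $j=1$ of the formula above gives $\nabla^2V\succeq cI$.

\paragraph{Gibbs measures.}
Let $V(x)=\sum_af_a(\la w_a,x\ra)$, where the $w_a$ are unit vectors with $cI\preceq\sum_aw_aw_a^\top\preceq C_0I$. Then $\nabla^2V\succeq c^2I$. The derivative of $\nabla^jV$ in a direction $v$ is $\sum_af_a^{(j+1)}(\la w_a,x\ra)\la w_a,v\ra\,w_a^{\otimes j}$. The Gram matrix of the tensors $w_a^{\otimes j}$ is an entrywise power of the Gram matrix of the $w_a$, so it has norm at most $C_0$ by Schur's inequality. Hence $\Lip(\nabla^jV)\le C_0C_{j+1}$.

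\medskip
Both families are therefore smooth. By Fact~\ref{fact:caff} they are $O(1)$-Lipschitz images of a Gaussian, so they are also concentrated.

\subsection{Proof of Lemma~\ref{lem:wishart}}\label{app:wishart}

\begin{proof}
On the set $M\succ-\sqrt d\,I$, the Wishart density of $M$ is proportional to $\exp(-|M|^2/2-\tr w_0(M))$, where $|M|^2=\frac12\tr M^2$ and
\[
w_0(x)=\frac{\sqrt d}2\,x-\frac{d-n-1}2\log\Big(1+\frac x{\sqrt d}\Big)-\frac{x^2}4 .
\]
We modify $w_0$ far from the spectrum of $M$. Let $L=n^{1/2+\epsilon/4}$, so that $L/\sqrt d\le n^{-\epsilon/4}$. Fix a smooth, compactly supported $\chi$ with $\chi(u)=u$ on $[-1,1]$. Define $w$ by $w(0)=0$, $w'(0)=w_0'(0)=(n+1)/(2\sqrt d)$, and
\[
w''(x)=\frac{d-n-1}{2d}\Big(1+\frac L{\sqrt d}\,\chi(x/L)\Big)^{-2}-\frac12 .
\]
Then $w=w_0$ on $[-L,L]$, and $\sup|w^{(j+1)}|=O(n^{-\epsilon/4}L^{1-j})$ for each fixed $j\ge1$.

Let $W=\tr w$, and let $\widetilde M$ have density proportional to $\exp(-|M|^2/2-W(M))$. By Lemma~\ref{lem:trace},
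\[
\Lip(\nabla^jW)=O(n^{-\epsilon j/4})=O(N^{-\epsilon j/8}),
\]
which is \eqref{eq:W}. Orthogonal invariance gives $\E\widetilde M=mI$ for some $m\in\R$.

Conditioned on having operator norm at most $L$, the matrices $M$ and $\widetilde M$ have the same law. It remains to show that this event fails with probability $e^{-\Omega(n)}$ for each.

With probability at least $1-2e^{-n/2}$, all singular values of $\Gamma$ lie within $2\sqrt n$ of $\sqrt d$ \cite{DS01}. In that case $\|M\|_{\op}\le8\sqrt n<L$.

By Lemma~\ref{lem:tv}(a), $\widetilde M$ is a $2$-Lipschitz image of a Gaussian. So $\E|\widetilde M-mI|=O(n)$, and $u^\top(\widetilde M-mI)u$ is $O(1)$-subgaussian for every unit vector $u$. A union bound over a $1/4$-net of the sphere gives $\|\widetilde M-mI\|_{\op}=O(\sqrt n)$ with probability $1-e^{-n}$. Finally, the score has mean zero, so $mI=-\E\nabla W(\widetilde M)$. Since $|\nabla W(0)|=O(n)$ and $\Lip(\nabla W)\le1/2$,
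\[
|mI|\le O(n)+\tfrac12\E|\widetilde M|\le O(n)+\tfrac12|mI| .
\]
As $|I|=\sqrt{n/2}$, this gives $|m|=O(\sqrt n)$. Hence $\|\widetilde M\|_{\op}\le L$ with probability $1-e^{-n}$.
\end{proof}

\section{The Low-Dimensional Regime}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $t$ be the threshold of $\rgg(n,d,p)$. Since $\sqrt d\,\la v_1,v_2\ra$ converges to a standard Gaussian, $t\sqrt d$ converges to a constant. Let $\psi(s)$ be the probability that a uniform point of the sphere is adjacent to both of two points with inner product $s$.

We claim that $\psi$ is nondecreasing and that $\psi'\ge c_p>0$ on $[-1/2,1/2]$ for large $d$. Replacing $t$ by $-t$ changes $\psi$ by a constant, so assume $t\ge0$. Project the uniform point onto the plane spanned by the two given points. The projection has a uniform angle and an independent length $R$, and $dR^2$ converges to $\chi^2_2$. Given $R\ge t$, each adjacency is an arc of half-length $\arccos(t/R)\le\pi/2$. Therefore
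\[
\psi(\cos\vartheta)=\frac1{2\pi}\,\E\big[(2\arccos(t/R)-\vartheta)_+\mathbf 1\{R\ge t\}\big],
\qquad
-\frac{d}{d\vartheta}\psi(\cos\vartheta)=\frac1{2\pi}\,\Pr\Big(R>\frac t{\cos(\vartheta/2)}\Big).
\]
If $|\cos\vartheta|\le1/2$, the last probability is at least $\Pr(R>2t)$, which is bounded below. This proves the claim.

The algorithm marks an edge of its input if the endpoints have fewer than $(n-2)\psi(t)-2\sqrt{n\log n}$ common neighbors. It outputs the set of endpoints of marked edges, and declares a planted clique if this set is nonempty.

By Hoeffding's inequality, with probability $1-o(1)$ every pair $i,j$ has $(n-2)\psi(\la v_i,v_j\ra)\pm2\sqrt{n\log n}$ common neighbors in the ambient graph. Planting increases this count by between $0$ and $k$. So no ambient edge is marked, and the output is empty under the null and contained in $S$ under planting.

Now let $i,j\in S$ satisfy $\la v_i,v_j\ra\le t-1/\sqrt d$. Their number of common neighbors is at most
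\[
(n-2)\big(\psi(t)-c_p/\sqrt d\big)+2\sqrt{n\log n}+k .
\]
Since $n/\sqrt d\gg\sqrt{n\log n}$ and $k\le\sqrt n$, the planted edge $ij$ is marked. Given $v_i$, each other $j\in S$ satisfies the inequality independently, with probability at least some $c'_p>0$. So every vertex of $S$ lies on a marked edge, except with probability $k(1-c'_p)^{k-1}+o(1)=o(1)$.
\end{proof}

\end{document}
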